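\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}

\newtheorem{theor}{Theorem}
\newtheorem{corr}[theor]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem{nt}[theo]{Notation}
\newtheorem{rmq}[theo]{Remark}
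\numberwithin{equation}{section}

\title{Proper actions of wreath products on $L^p$ spaces\\ and the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\renewcommand\contentsname{Table of contents}
\maketitle

\begin{abstract}
We prove that the wreath product of any two countable groups with property $PL^p$ has property $PL^q$ for every $q>p$, and we give a permutational version of this result. The acting group need not have the Haagerup property. We then show that the strict inequality cannot be removed: if $\G$ is a cocompact lattice in $\Sp(n,1)$ and $2\le n\le 7$, then $\G$ has property $PL^{4n+2}$ but $(\Z/2\Z)\wr\G$ does not. The proof uses a Bochner formula for $p$-harmonic functions to describe all the cocycles of $\G$ on $L^{4n+2}$ spaces. It also shows that $4n+2$ is the exact threshold for the fixed point property of these lattices on $L^p$ spaces.
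\end{abstract}

\section{Introduction}

For $1\le p<\infty$, a locally compact second countable group has \emph{property $PL^p$} if it acts continuously and metrically properly by affine isometries on some $L^p$ space. When $p\le2$ this is the Haagerup property. For large $p$ the class is much wider: by a theorem of Yu \cite{Yu}, each hyperbolic group has property $PL^p$ for some $p$, even if it has Kazhdan's property (T). Marrakchi and de la Salle \cite{MdlS} showed that $PL^p$ implies $PL^q$ for $q\ge p$. The admissible exponents of a group $G$ therefore form a half-line, possibly empty, with endpoint the \emph{critical exponent}
$$p(G)=\inf\{p\ge1 \mid G\text{ has property }PL^p\}\in[1,\infty].$$

Cornulier, Stalder and Valette \cite{CSV} proved that wreath products of Haagerup groups are Haagerup, by lifting measured walls from $G$ to $H\wr G$; Genevois \cite{Gen} gave another proof with median spaces. Arnt \cite{Arnt} introduced spaces with labelled partitions, in which walls are replaced by scalar functions, and obtained the following statement \cite[Theorem 3]{Arnt}: \emph{if $p>1$, $p\notin\{4,6,8,\dots\}$, $H$ has property $PL^p$, $G$ is Haagerup and $L$ is co-Haagerup in $G$, then $H\wr_{G/L}G$ has property $PL^p$.} All these results use walls or a median structure for the acting group, so none of them applies when $G$ is an infinite Kazhdan group. We know of no earlier result that covers this case.

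Our first theorem removes the Haagerup assumptions and the restriction on even exponents. We call a subgroup $L$ \emph{co-$PL^p$} in $G$ if $G$ has an isometric affine action on an $L^p$ space, with an $L$-fixed point $v$, such that $\|g\cdot v-v\|\to\infty$ as $gL\to\infty$ in $G/L$.

\begin{theor}\label{thm_wreath}
Let $H,G$ be countable groups, $L$ a subgroup of $G$ and $1\le p<q<\infty$. If $H$ and $G$ have property $PL^q$ and $L$ is co-$PL^p$ in $G$, then $H\wr_{G/L}G$ has property $PL^q$.
\end{theor}

A Hilbert space embeds linearly and equivariantly in an $L^p$ space by means of Gaussian variables, so a co-Haagerup subgroup is co-$PL^p$ for all $p$. Hence Theorem \ref{thm_wreath} contains Arnt's theorem. For trivial $L$, it computes the critical exponent of every standard wreath product.

\begin{corr}\label{cor_exponent}
For all countable groups $H$ and $G$, we have $p(H\wr G)=\max(p(H),p(G))$. In particular, a wreath product of two hyperbolic groups acts properly on some $L^p$ space.
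\end{corr}

It remains to decide whether one can take $q=p$, as one can for $p\le 2$ by \cite{CSV}. We show that in general one cannot. Recall that $\Sp(n,1)$ has actions without fixed point \cite{Pan}, and even proper actions \cite{CTV}, on $L^p$ spaces for $p>4n+2$. Nishikawa \cite{Nis} obtained a proper action for $p=4n+2$. Thus the lattices of $\Sp(n,1)$ have property $PL^{4n+2}$.

\begin{theor}\label{thm_sharp}
Let $2\le n\le7$, let $\G$ be a cocompact lattice in $\Sp(n,1)$ and let $H$ be a non-trivial countable group. Then $H\wr\G$ has property $PL^q$ if, and only if, $H$ has property $PL^q$ and $q>4n+2$.

In particular, property $PL^p$ is not stable under wreath products for $p=10,14,18,22,26,30$.
\end{theor}

For instance, the admissible exponents of the finitely generated group $(\Z/2\Z)\wr\G$ form the \emph{open} half-line $(4n+2,\infty)$. Combining the proofs of the two theorems also gives a statement about the lattices themselves.

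\begin{corr}\label{cor_fixed}
Let $2\le n\le 7$, $1<r<\infty$, and let $G$ be $\Sp(n,1)$ or one of its cocompact lattices. Every continuous isometric affine action of $G$ on an $L^r$ space has a fixed point if, and only if, $r<4n+2$.
\end{corr}

The problem of computing such thresholds goes back to Gromov; see the introduction of \cite{MdlS}, where the threshold of $\Sp(n,1)$ is placed in $(2,4n+2]$. To our knowledge its value was not known for any $n\ge2$.

Theorem \ref{thm_wreath} is proved in Section \ref{sec_wreath}. We adapt the lifting of walls of \cite{CSV} to real labelling functions, whose zero sets play the role of half-spaces. These functions are obtained by the integration over translations and scales of \cite{MdlS}. In Section \ref{sec_horizontal} we study an explicit family of labelling functions on quaternionic hyperbolic space. In Section \ref{sec_rigid} we show that this family accounts for every cocycle at the exponent $4n+2$, using a non-linear version of the Bochner method of Corlette \cite{Cor} and Mok--Siu--Yeung \cite{MSY}. Theorem \ref{thm_sharp} and Corollary \ref{cor_fixed} are deduced in Section \ref{sec_critical}.

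The assumption $n\le7$ is needed for the sign of one coefficient, in Lemma \ref{lem_positive}. We do not know whether Theorem \ref{thm_sharp} holds for $n\ge8$, nor whether $PL^p$ is stable under wreath products for the remaining values of $p>2$.

\tableofcontents

\section{Preliminaries}

Banach spaces are real throughout, and countable groups are discrete.

\subsection{Isometric affine actions and labelled partitions}\label{sub_labelled}

We write an isometric affine action as $g\cdot v=\pi(g)v+b(g)$. Here $\pi$ is the linear part and $b$ is the cocycle, so that $b(gg')=b(g)+\pi(g)b(g')$. The action is proper when $\|b(g)\|\to\infty$ as $g\to\infty$.

We need the following special case of the construction of \cite[Section 3]{Arnt}. Let a countable group $G$ act on a set $S$, and act on a measure space $\cP$ preserving the measure. Let $(\lambda_z:S\to\R)_{z\in\cP}$ be a measurable family of \emph{labelling functions} such that $\lambda_{gz}(gs)=\lambda_z(s)$. Assume that the \emph{separation map}
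$$c(s,s'):z\longmapsto\lambda_z(s)-\lambda_z(s')$$
takes its values in $L^q(\cP)$. Then, for any $s_0\in S$, the map $g\mapsto c(gs_0,s_0)$ is a cocycle for the natural representation of $G$ on $L^q(\cP)$. The resulting action is defined on the whole of $L^q(\cP)$, so even exponents need no special treatment.

\subsection{On isometries of $L^p$ spaces}

An isometric affine action of a countable group $G$ on an $L^p$ space preserves a separable closed sublattice. We may therefore assume that the space is $L^p(\Omega,\mu)$ with $(\Omega,\mu)$ standard and $\sigma$-finite. If $p\ne2$, the Banach--Lamperti theorem \cite{Lam} gives a non-singular action of $G$ on $\Omega$ and real functions $J_g$ such that
\begin{equation}\label{eq_lamperti}
(\pi(g)v)(\omega)=J_g(\omega)\,v(g^{-1}\omega),\qquad |J_g|^p=\frac{dg_*\mu}{d\mu}.
\end{equation}

\begin{theo}[Bader, Furman, Gelander, Monod {\cite[Theorem A]{BFGM}}]\label{th_BFGM}
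Let $\G$ be a group with property (T), $\Sigma$ a finite generating set, and $\pi$ a linear isometric representation of $\G$ on $L^p(\Omega,\mu)$. There is a constant $C$ such that each $v$ lies within distance $C\max_{s\in\Sigma}\|\pi(s)v-v\|$ of the subspace of invariant vectors.
\end{theo}

\begin{theo}[Marrakchi, de la Salle {\cite[Theorem 4.3]{MdlS}}]\label{th_MdlS}
Let $b$ be the cocycle of a continuous isometric affine action of a topological group $G$ on an $L^p$ space, and let $p<s<\infty$. There are a continuous measure preserving action of $G$ on a $\sigma$-finite space $(\Omega,\mu)$ and a function $k\in L^\infty(\Omega,\mu)$ such that $g\mapsto gk-k$ is a continuous cocycle in $L^s(\Omega,\mu)$ and
$$\|gk-k\|_s^s=\|b(g)\|_p^p\qquad(g\in G).$$
In particular, $PL^p$ implies $PL^s$.
\end{theo}

The scalars in \cite{MdlS} are complex. This makes no difference here, because a real action complexifies isometrically and the function $k$ constructed there is real.

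\subsection{Quaternionic hyperbolic space}\label{sub_geometry}

Let $n\ge2$ and let $X$ be the symmetric space of $\Sp(n,1)$, of real dimension $4n$, with sectional curvatures in $[-4,-1]$. Fix $o\in X$ and let $B_R$ be the ball of centre $o$ and radius $R$. We recall some classical facts.

The quaternionic structure is a parallel bundle of skew-symmetric endomorphisms. It has local frames $I_1,I_2,I_3$ satisfying the quaternion relations, which may be chosen with $\nabla I_a=0$ at any given point. For a tangent vector $e$, we write $\HH e$ for the span of $e,I_1e,I_2e,I_3e$. The curvature tensor is
\begin{multline*}
R(Y,Y')\xi=-\ip{Y'}{\xi}Y+\ip{Y}{\xi}Y'\\
-\sum_{a=1}^3\big(\ip{I_aY'}{\xi}I_aY-\ip{I_aY}{\xi}I_aY'-2\ip{I_aY}{Y'}I_a\xi\big).
\end{multline*}
Consequently, if $(\eps_j)$ is an orthonormal basis,
\begin{equation}\label{eq_curv}
\Ric(\xi,\xi)=-(4n+8)|\xi|^2,\quad \sum_jR(\eps_j,I_a\eps_j)=8nI_a,\quad \ip{R(I_a\xi,\xi)\xi}{I_a\xi}=-4|\xi|^4.
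\end{equation}

For each $\eta\in\partial X$ there are horospherical coordinates $(y,z,h)\in\HH^{n-1}\times\operatorname{Im}\HH\times(0,\infty)$ with $\eta$ at infinity and $o=(0,0,1)$. In these coordinates (see \cite{KP}, up to normalisation),
\begin{equation}\label{eq_metric}
ds^2=\frac{dh^2+|dy|^2}{h^2}+\frac{|dz-2\operatorname{Im}(y^*dy)|^2}{4h^4},\qquad
\cosh^2d(o,\cdot)=\frac{(1+h^2+|y|^2)^2+|z|^2}{4h^2}.
\end{equation}
The coordinates extend continuously to $(X\cup\partial X)\smallsetminus\{\eta\}$. The volume is a constant multiple of $h^{-(4n+3)}dy\,dz\,dh$. The function $h=h_\eta$ depends only on $\eta$ and $o$, since $-\log h$ is a Busemann function. We have $|\nabla h|=h$ and $\HH\nabla h=\ker dy$, and $\nabla h$ points towards $\eta$. If $f$ is a function of $y$ alone, then
\begin{equation}\label{eq_functionofy}
|\nabla f|=h\,|\nabla_yf|,\qquad \Delta f=h^2\Delta_yf,
\end{equation}
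where $\nabla_y$ and $\Delta_y$ are the Euclidean operators.

Finally, the Poisson kernel of $X$ is $h_\eta^{4n+2}$. The visual probability measures satisfy $d\nu_x(\eta)=h_\eta(x)^{4n+2}d\nu_o(\eta)$, and every positive harmonic function equals $\int h_\eta^{4n+2}dm(\eta)$ for a finite positive measure $m$ on $\partial X$ (see for instance \cite{AS}).

\section{Wreath products above the critical exponent}\label{sec_wreath}

In this section we prove Theorem \ref{thm_wreath}. Let $H,G$ be countable groups and $L$ a subgroup of $G$. Put $I=G/L$, $i_0=L$ and $W=\bigoplus_IH$. The group $G$ acts on $W$ by the shift $\rho$, and $H\wr_IG=W\rtimes_\rho G$.

Fix $1\le p<q$ and a cocycle $b$ of $G$ on an $L^p$ space which vanishes on $L$. It defines a $G$-invariant kernel on $I$,
$$\psi(gL,g'L)=\|b(g)-b(g')\|_p^p.$$

\subsection{Labelling functions with large zero sets}

\begin{lem}\label{lem_tent}
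There are a measure preserving action of $G$ on a $\sigma$-finite space $(Y,\nu)$, measurable functions $F_i:Y\to[0,1]$ with $F_{gi}(gy)=F_i(y)$, and constants $0<K'\le K<\infty$ such that, for all $i,j\in I$,
$$\int_Y|F_i-F_j|^q\,d\nu=K\psi(i,j),\qquad \int_{\{F_j=0\}}F_i^q\,d\nu=K'\psi(i,j).$$
\end{lem}

\begin{proof}
Choose $s\in(p,q)$ and let $(\Omega,\mu)$ and $k$ be given by Theorem \ref{th_MdlS}. Since $b$ vanishes on $L$, the function $k$ is $L$-invariant. After discarding an invariant null set we may define $k_{gL}=gk$, and then $\|k_i-k_j\|_s^s=\psi(i,j)$.

Let $Y=\Omega\times(0,\infty)\times\R$ with $d\nu=d\mu(\omega)\,r^{s-2}dr\,dt$, and let $G$ act on the first factor. With $\vp(t)=\max(0,1-|t|)$, set
$$F_i(\omega,r,t)=\vp\Big(\frac{t-k_i(\omega)}r\Big).$$
Define
$$K=\iint\Big|\vp\Big(\frac tr\Big)-\vp\Big(\frac{t-1}r\Big)\Big|^qr^{s-2}\,dt\,dr,\qquad
K'=\iint_{|t-1|\ge r}\vp\Big(\frac tr\Big)^qr^{s-2}\,dt\,dr.$$
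Clearly $0<K'\le K$. For fixed $r$, the difference in the first integral is supported on a set of length at most $4r$ and is bounded by $\min(1,1/r)$. Hence
$$K\le4\int_0^\infty r^{s-1}\min(1,r^{-q})\,dr<\infty.$$

Fix $\omega$ and put $d=k_j(\omega)-k_i(\omega)$. If $d\ne0$, substitute $t=k_i(\omega)+d\,t'$ and $r=|d|r'$. The two integrals of the statement, taken in $(r,t)$ only, become $K|d|^s$ and $K'|d|^s$. If $d=0$, both vanish. It remains to integrate in $\omega$.
\end{proof}

\subsection{Labelled partitions for the permutational wreath product}

\begin{prop}\label{prop_lift}
The group $H\wr_IG$ has an isometric affine action on an $L^q$ space whose cocycle $b_1$ satisfies
$$\|b_1(w,g)\|_q^q\ge K'\psi(i_0,j)\qquad\text{for all }(w,g)\in H\wr_IG\text{ and }j\in\supp(w).$$
\end{prop}

\begin{proof}
For $y\in Y$, let $S_y=\{j\in I\mid F_j(y)=0\}$, so that $S_{gy}=gS_y$. For $S\subset I$, let $w\mapsto w|_S$ be the endomorphism of $W$ which replaces the coordinates outside $S$ by the identity. Consider
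$$\cP=\{(y,v)\in Y\times W\mid\supp(v)\subset S_y\},$$
with the product of $\nu$ and the counting measure. The wreath product acts on $W\times I$ and on $\cP$ by
$$(w,g)(w',i)=(w\,\rho(g)w',\,gi),\qquad (w,g)(y,v)=(gy,\;w|_{S_{gy}}\,\rho(g)v).$$
The second action maps the fibre over $y$ bijectively onto the fibre over $gy$, so it preserves the measure. Define labelling functions on $W\times I$ by
$$\lambda_{(y,v)}(w,i)=\begin{cases}F_i(y)&\text{if }w|_{S_y}=v,\\0&\text{otherwise.}\end{cases}$$
This family is equivariant because $(w\,\rho(g)w')|_{S_{gy}}=w|_{S_{gy}}\,\rho(g)(w'|_{S_y})$.

The element $w|_{S_y}$ is non-trivial exactly when $y$ belongs to $Y_w=\bigcup_{j\in\supp(w)}\{F_j=0\}$. Summing over $v$, we obtain
$$\|c((w,i),(e,i_0))\|_q^q=\int_{Y\smallsetminus Y_w}|F_i-F_{i_0}|^q\,d\nu+\int_{Y_w}(F_i^q+F_{i_0}^q)\,d\nu.$$
By Lemma \ref{lem_tent}, this is at most
$$K\psi(i,i_0)+K'\sum_{j\in\supp(w)}\big(\psi(i,j)+\psi(i_0,j)\big)<\infty,$$
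and at least $K'\psi(i_0,j)$ for each $j\in\supp(w)$. We conclude by Section \ref{sub_labelled}, with base point $(e,i_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_wreath}]
As $L$ is co-$PL^p$, we can choose $b$ so that $\psi(i_0,j)\to\infty$ when $j\to\infty$ in $I$. Let $b_1$ be given by Proposition \ref{prop_lift}. Let $b_G$ and $b_H$ be proper cocycles of $G$ and $H$ on $L^q$ spaces $E_G$ and $E_H$.

The wreath product acts on $E_G$ through $G$. It also acts on the $L^q$ space $\ell^q(I;E_H)$, with $W$ acting coordinatewise and $G$ permuting the coordinates. The $\ell^q$-direct sum of the three actions has a cocycle $b_2$ with
$$\|b_2(w,g)\|^q=\|b_1(w,g)\|^q+\|b_G(g)\|^q+\sum_{i\in I}\|b_H(w_i)\|^q.$$
A bound on the first term confines $\supp(w)$ to a finite subset of $I$. Bounds on the other two confine $g$ and all the $w_i$ to finite sets. So $b_2$ is proper.
\end{proof}

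\begin{proof}[Proof of Corollary \ref{cor_exponent}]
Both $H$ and $G$ are subgroups of $H\wr G$, which gives one inequality. If $q>\max(p(H),p(G))$, choose $p$ strictly between these two numbers. By Theorem \ref{th_MdlS}, $H$ and $G$ have $PL^p$ and $PL^q$, so Theorem \ref{thm_wreath} applies with $L$ trivial. The last assertion follows from \cite{Yu}.
\end{proof}

\section{Labelled partitions on quaternionic hyperbolic space}\label{sec_horizontal}

From now on, $n\ge2$ and
$$p=4n+2.$$
The letters $c$ and $C$ denote positive constants which may change from line to line.

\subsection{Horizontal functions}

\begin{df}
Let $\eta\in\partial X$ and take horospherical coordinates with $\eta$ at infinity. A \emph{horizontal function with pole $\eta$} is an $\R$-linear function of $y$. These functions form a vector space $V_\eta$, with the Euclidean norm $\|\ell\|_o=|\nabla\ell(o)|$.
\end{df}

If $\ell\in V_\eta$, then $\ell(o)=0$ and $|\nabla\ell|=\|\ell\|_oh_\eta$. Hence $|\ell(x)|\le e^{d(o,x)}\|\ell\|_o$. Moreover, $\ell$ is bounded outside every neighbourhood of $\eta$ in $X\cup\partial X$. Using $\ell\mapsto\nabla\ell(o)$, we view the spaces $V_\eta$ as the fibres of a subbundle of $\partial X\times T_oX$.

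\begin{lem}\label{lem_intrinsic}
A smooth function $f$ on $X$ belongs to $V_\eta+\R$ if, and only if, $f$ is harmonic, $|\nabla f|/h_\eta$ is constant and $\nabla f\perp\HH\nabla h_\eta$.
\end{lem}

\begin{proof}
The last condition means that $f$ depends only on $y$. By \eqref{eq_functionofy}, the other two then mean that $f$ is a harmonic function on $\R^{4n-4}$ whose gradient has constant length. By Liouville's theorem, these are exactly the affine functions.
\end{proof}

In particular, $V_\eta$ does not depend on the choice of coordinates, and $\Sp(n,1)$ permutes the spaces $V_\eta+\R$.

\begin{lem}\label{lem_balls}
For $R\ge3$, $\eta\in\partial X$ and $\ell\in V_\eta$ with $\|\ell\|_o=1$, we have
$$\vol(B_R)\le Ce^{pR},\qquad\int_{B_R}h_\eta^p\le Ce^{pR},\qquad cRe^{pR}\le\int_{B_R}|\ell|^p\le CRe^{pR},$$
with constants depending only on $n$.
\end{lem}

\begin{proof}
Put $T=\cosh R$. By \eqref{eq_metric},
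$$\Big\{\tfrac3T\le h\le\tfrac T3,\ |y|^2\le\tfrac{hT}3,\ |z|\le hT\Big\}\subset B_R\subset\Big\{\tfrac1{2T}\le h\le2T,\ |y|^2\le2hT,\ |z|\le2hT\Big\}.$$
Consider the slice at height $h$ of either of the two outer sets. Its Lebesgue measure is a constant times $(hT)^{p/2}$, and the Lebesgue integral of $|\ell|^p$ over it is a positive constant times $(hT)^p$. Integrating against $h^{-p-1}dh$ gives all the estimates.
\end{proof}

\subsection{A proper action at the exponent $4n+2$}

The next result is due to Nishikawa \cite[Proposition 2.10]{Nis}. We include a short proof in which the horizontal functions serve as labelling functions.

\begin{prop}\label{prop_proper}
The group $\Sp(n,1)$, and hence each of its lattices, has property $PL^{4n+2}$.
\end{prop}

\begin{proof}
The group acts on the set $\cP$ of non-constant elements of $\bigcup_\eta(V_\eta+\R)$, taken modulo constants. Consider the measurable functions $F$ on $\cP$ with $F(t\ell)=tF(\ell)$ for $t>0$. For $x\in X$, let $S_x(\eta)=\{\ell\in V_\eta\mid|\nabla\ell(x)|=1\}$, with its uniform probability measure, and put
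$$\|F\|^p=\int_{\partial X}\int_{S_x(\eta)}|F(\ell)|^p\,d\ell\,d\nu_x(\eta).$$
Since $S_x(\eta)=h_\eta(x)^{-1}S_o(\eta)$ and $d\nu_x=h_\eta(x)^pd\nu_o$, this norm does not depend on $x$. It is therefore invariant, and we obtain a continuous isometric representation on an $L^p$ space. The separation map $c(x,x')(\ell)=\ell(x)-\ell(x')$ gives a continuous cocycle $g\mapsto c(go,o)$.

The function $x\mapsto\|c(x,o)\|^p$ depends only on $d(o,x)$. It is an average of the subharmonic functions $|\ell|^p$ with $\|\ell\|_o=1$, so by the maximum principle it is non-decreasing in $d(o,x)$. By Lemma \ref{lem_balls}, its mean over $B_R$ is at least $cR$. Hence it tends to infinity.
\end{proof}

\subsection{Growth along a lattice}

Let $\G$ be a torsion-free cocompact lattice in $\Sp(n,1)$, and let $\cD\subset B_{R_0}$ be a measurable fundamental domain for its action on $X$.

\begin{nt}
Put $\G_R=\{\g\in\G\mid d(o,\g o)\le R\}$. For a map $\phi$ from $\G$ to a normed space, set
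$$N_R(\phi)=\Big(\frac1{Re^{pR}}\sum_{\g\in\G_R}\|\phi(\g)\|^p\Big)^{1/p},\qquad N(\phi)=\limsup_{R\to\infty}N_R(\phi).$$
A function on $X$ is regarded as a function on $\G$ through $\g\mapsto\g o$.
\end{nt}

Since $\#\G_R\le Ce^{pR}$, we have $N_R(\phi)\to0$ when $\phi$ is bounded. Since $\G_R$ is symmetric, $N_R$ is unchanged when $\phi(\g)$ is replaced by $\phi(\g^{-1})$. The next lemma says that, for these seminorms, horizontal functions with distinct poles behave as if they had disjoint supports.

\begin{lem}\label{lem_poles}
Let $(\eta_k)$ be a finite or countable family of distinct points of $\partial X$. Let $\ell_k\in V_{\eta_k}$ satisfy $\sum_k\|\ell_k\|_o<\infty$, and put $\ell=\sum_k\ell_k$. Then $N_R(\ell)\le C\sum_k\|\ell_k\|_o$ for all $R\ge3$, and
$$c\sum_k\|\ell_k\|_o^p\le\liminf_{R\to\infty}N_R(\ell)^p\le\limsup_{R\to\infty}N_R(\ell)^p\le C\sum_k\|\ell_k\|_o^p.$$
The constants depend only on $\G$ and $o$.
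\end{lem}

\begin{proof}
Suppose first that there is a single pole $\eta$. For $x\in\g\cD$, we have
$$|\ell(x)-\ell(\g o)|\le R_0e^{R_0}\|\ell\|_oh_\eta(x).$$
Moreover $B_{R-R_0}\subset\G_R\cD\subset B_{R+R_0}$. So both assertions follow from Lemma \ref{lem_balls} and Minkowski's inequality. The triangle inequality then gives the first assertion in general.

For finitely many poles, choose pairwise disjoint neighbourhoods $O_k$ of the $\eta_k$ in $X\cup\partial X$. Each $\ell_k$ differs from $\ell_k\mathbf 1_{O_k}$ by a bounded function, and $N_R^p$ is additive on functions with disjoint supports. Thus $N_R(\ell)^p-\sum_kN_R(\ell_k)^p\to0$, which proves the second assertion in this case. For infinitely many poles, the first assertion shows that the tails of the series are small for $N_R$, uniformly in $R$.
\end{proof}

\section{Isometric affine actions at the exponent $4n+2$}\label{sec_rigid}

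The aim of this section is to show that every cocycle at the exponent $p=4n+2$ comes from horizontal functions.

\begin{theo}\label{th_rigid}
Let $2\le n\le7$ and let $\G$ be a torsion-free cocompact lattice in $\Sp(n,1)$. Let $\G$ act by affine isometries on $L^p(\Omega,\mu)$, where $(\Omega,\mu)$ is standard and $\sigma$-finite. Then there are $v\in L^p(\Omega,\mu)$ and a measurable family $\eta_\omega\in\partial X$, $\ell_\omega\in V_{\eta_\omega}$, with $\int\|\ell_\omega\|_o^p\,d\mu<\infty$, such that
$$(\g\cdot v-v)(\omega)=\ell_\omega(\g o)\qquad\text{for all }\g\in\G\text{ and almost all }\omega.$$
\end{theo}

\subsection{Three divergence formulas}

A function $f\in W^{1,p}_{\rm loc}(X)$ is \emph{$p$-harmonic} if $\dv(|\nabla f|^{p-2}\nabla f)=0$ in the weak sense. Such a function is of class $C^1$ with locally H\"older gradient \cite{DiB,Tol}. By elliptic regularity, it is smooth on the open set $U=\{\nabla f\ne0\}$.

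\begin{nt}\label{nt_hessian}
For a $p$-harmonic function $f$, put $\xi=\nabla f$ and $u=|\xi|$. On $U$, let $A=\nabla\xi$ be the Hessian, viewed as a symmetric endomorphism, and put
$$e=\xi/u,\qquad e_a=I_ae,\qquad A'=\sum_aI_aAI_a,$$
$$\tau=\tr A,\qquad\alpha=\ip{Ae}e,\qquad\beta_a=\ip{Ae}{e_a},\qquad\sigma=\sum_a\ip{Ae_a}{e_a}.$$
The index $a$ runs over $1,2,3$, and endomorphisms carry the Hilbert--Schmidt inner product.
\end{nt}

We have $\nabla u=Ae$, and the equation satisfied by $f$ reads
\begin{equation}\label{eq_pharm}
\tau=-(p-2)\alpha.
\end{equation}
Consider the following vector fields on $U$, which do not depend on the choice of frame $(I_a)$:
\begin{gather*}
Z_1=u^{p-2}(A\xi-\tau\xi),\qquad Z_2=u^{p-2}A'\xi,\\
Z_3=u^{p-4}\sum_a\big(\ip{A\xi}{I_a\xi}I_a\xi-\ip{AI_a\xi}{I_a\xi}\xi\big).
\end{gather*}
For $p=2$, the first two would give the classical Bochner identities, as in \cite{Cor,MSY}. The third depends on the quaternionic line of the gradient, and it is what allows us to reach the exponent $4n+2$.

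\begin{lem}\label{lem_div}
On $U$, we have
$$\dv Z_1=u^{p-2}Q_1-(4n+8)u^p,\quad\dv Z_2=u^{p-2}Q_2-12n\,u^p,\quad\dv Z_3=u^{p-2}Q_3-12u^p,$$
where
\begin{align*}
Q_1&=|A|^2+(p-2)|Ae|^2,\\
Q_2&=\ip{A'}A+(p-2)\ip{A'e}{Ae},\\
Q_3&=\sum_a|Ae_a|^2+3\ip{A'e}{Ae}+(p-4)|\beta|^2+2\alpha\sigma.
\end{align*}
\end{lem}

\begin{proof}
We compute at a point where $\nabla I_a=0$. We use \eqref{eq_curv} and the identity
$$(\nabla_YA)Y'-(\nabla_{Y'}A)Y=R(Y,Y')\xi.$$

\emph{First field.} We have $\dv(A\xi-\tau\xi)=|A|^2-\tau^2+\Ric(\xi,\xi)$. Differentiating the factor $u^{p-2}$ contributes $(p-2)u^{p-2}(|Ae|^2-\tau\alpha)$. The two terms containing $\tau$ cancel by \eqref{eq_pharm}.

\emph{Second field.} Replacing the basis $(\eps_j)$ by $(I_a\eps_j)$ shows that
$$\sum_j(\nabla_{\eps_j}A)I_a\eps_j=-\sum_j(\nabla_{I_a\eps_j}A)\eps_j=\frac12\sum_jR(\eps_j,I_a\eps_j)\xi=4nI_a\xi.$$
As $\nabla_{\eps_j}A$ is symmetric, it follows that
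$$\dv(A'\xi)=\ip{A'}A-\sum_{a,j}\ip{(\nabla_{\eps_j}A)I_a\eps_j}{I_a\xi}=\ip{A'}A-12nu^2.$$
The factor $u^{p-2}$ contributes $(p-2)u^{p-2}\ip{A'e}{Ae}$.

\emph{Third field.} Let $Y=I_a\xi$. Then $\nabla Y=I_aA$ has trace zero, so
\begin{align*}
\dv(\ip{A\xi}YY)&=\ip{(\nabla_YA)\xi}Y+|AY|^2+\ip{A\xi}{I_aAY},\\
\dv(\ip{AY}Y\xi)&=\ip{(\nabla_\xi A)Y}Y-2\ip{A\xi}{I_aAY}+\tau\ip{AY}Y.
\end{align*}
Subtracting and summing over $a$ gives
$$-12u^4+u^2\Big(\sum_a|Ae_a|^2+3\ip{A'e}{Ae}-\tau\sigma\Big).$$
The factor $u^{p-4}$ contributes $(p-4)u^{p-2}(|\beta|^2-\alpha\sigma)$. Finally, $-\tau\sigma-(p-4)\alpha\sigma=2\alpha\sigma$ by \eqref{eq_pharm}.
\end{proof}

The critical set of $f$ does not interfere with integration by parts.

\begin{lem}\label{lem_parts}
For $\vp\in C_c^\infty(X)$ and $i=1,2,3$, we have
$$\int_U\vp^2u^{p-2}|A|^2\le C\int_X(\vp^2+|\nabla\vp|^2)u^p,\qquad\int_U\vp\dv Z_i=-\int_U\ip{Z_i}{\nabla\vp}.$$
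Here $C$ depends only on $n$, and all the integrals converge absolutely.
\end{lem}

\begin{proof}
We use the pointwise bounds
\begin{equation}\label{eq_bounds}
|\nabla u|\le|A|,\qquad|Z_i|\le Cu^{p-1}|A|,\qquad|Z_i|+|\dv Z_i|\le C(u^{p-2}|A|^2+u^p).
\end{equation}
Let $\chi$ be smooth and non-decreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $\chi_t=\chi(u/t)$ for $t>0$. Since $u$ is continuous, $\vp\chi_t$ is smooth with compact support in $U$.

By \eqref{eq_pharm}, $\ip{Z_1}{\nabla u}=u^{p-1}(|Ae|^2+(p-2)\alpha^2)\ge0$, so $\ip{Z_1}{\nabla\chi_t}\ge0$. Integrating the formula for $\dv Z_1$ against $\vp^2\chi_t$ therefore gives
$$\int\vp^2\chi_tu^{p-2}|A|^2\le(4n+8)\int\vp^2u^p+C\int|\vp||\nabla\vp|\chi_tu^{p-1}|A|.$$
We absorb the last term by Young's inequality and let $t\to0$. This proves the first assertion, and absolute convergence follows from \eqref{eq_bounds}.

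Now $\int\dv(\vp\chi_tZ_i)=0$. The term containing $\nabla\chi_t$ is bounded by
$$C\int_{\{t\le u\le2t\}}|\vp|\,u^{p-2}|A|^2,$$
which tends to $0$ with $t$. The second assertion follows by dominated convergence.
\end{proof}

\subsection{A non-negative combination}

Set
$$\kappa_1=3(n+4),\qquad\kappa_2=-(5n-2),\qquad\kappa_3=4(n^2-2n-2),\qquad Q=\sum_{i=1}^3\kappa_iQ_i.$$
We have $(4n+8)\kappa_1+12n\kappa_2+12\kappa_3=0$. So the curvature terms of Lemma \ref{lem_div} cancel:
\begin{equation}\label{eq_bochner}
\dv(\kappa_1Z_1+\kappa_2Z_2+\kappa_3Z_3)=u^{p-2}Q.
\end{equation}

\begin{lem}\label{lem_positive}
If $2\le n\le7$, then $Q\ge0$ on $U$. At a point where $Q=0$, we have
$$\tau=\sigma=0,\qquad Ae\perp\HH e,\qquad Q_3=12|Ae|^2,\qquad Q_1\ge(4n+8)|Ae|^2.$$
\end{lem}

\begin{proof}
Let $E=\HH e$. We name the blocks of $A$ with respect to $E\oplus E^\perp$.
\begin{itemize}
\item The $3\times3$ matrix $(\ip{Ae_a}{e_{a'}})$ equals $\frac\sigma3\mathrm{Id}+B_0$, with $B_0$ traceless.
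\item The projections of $Ae$ and $Ae_a$ on $E^\perp$ are written $v_0$ and $I_av_a$. We put $\bar v=\frac13(v_1+v_2+v_3)$ and $s^2=\sum_a|v_a-\bar v|^2$.
\item The compression of $A$ to $E^\perp$ equals $\frac\vartheta{4n-4}\mathrm{Id}+B_++B_-$. Here $B_+$ is traceless and commutes with the $I_a$, and $B_-$ is orthogonal to the commutant of the $I_a$.
\end{itemize}
Equation \eqref{eq_pharm} says that $\vartheta=-((4n+1)\alpha+\sigma)$. From the definitions,
\begin{align*}
|A|^2&=\alpha^2+2|\beta|^2+\tfrac13\sigma^2+|B_0|^2+2(|v_0|^2+3|\bar v|^2+s^2)+|B_+|^2+|B_-|^2+\tfrac{\vartheta^2}{4n-4},\\
|Ae|^2&=\alpha^2+|\beta|^2+|v_0|^2,\\
\textstyle\sum_a|Ae_a|^2&=|\beta|^2+\tfrac13\sigma^2+|B_0|^2+3|\bar v|^2+s^2.
\end{align*}
The endomorphism $A_+=\frac14(A-A')$ is the orthogonal projection of $A$ on the commutant of the $I_a$. This projection respects the blocks, and a symmetric endomorphism of $E$ which commutes with the $I_a$ is scalar. Hence
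$$4A_+e=(\alpha+\sigma)e+v_0+3\bar v,\qquad 4|A_+|^2=(\alpha+\sigma)^2+2|v_0+3\bar v|^2+4|B_+|^2+\tfrac{4\vartheta^2}{4n-4}.$$
We have $\ip{A'}A=|A|^2-4|A_+|^2$, and the first formula gives $\ip{A'e}{Ae}=|\beta|^2-\alpha\sigma-3\ip{v_0}{\bar v}$. Substituting, and using $p=4n+2$, we find the following coefficients.
$$\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccc|c}
&Q_1&Q_2&Q_3&Q\\\hline
|v_0|^2&p&0&0&3p(n+4)\\
\ip{v_0}{\bar v}&0&-12(n+1)&-9&6p(n+4)\\
|\bar v|^2&6&-12&3&3p(n+4)\\
s^2&2&2&1&4(n^2-3n+5)\\
p|\beta|^2+|B_0|^2&1&1&1&2(n-1)(2n-3)\\
|B_+|^2&1&-3&0&18n+6\\
|B_-|^2&1&1&0&2(7-n)\\
\alpha^2&4n+1&0&0&3(n+4)(4n+1)\\
\alpha\sigma&0&-p&-1&16n^2+10n+4\\
\sigma^2/3&1&-2&1&n(4n+5)\\
\vartheta^2/(4n-4)&1&-3&0&18n+6
\end{array}$$
In $Q$, the first three rows add up to $3p(n+4)|v_0+\bar v|^2$. The next three coefficients are positive, and that of $|B_-|^2$ is non-negative because $n\le7$. The last four rows add up to
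$$3(n+4)(4n+1)\alpha^2+(16n^2+10n+4)\alpha\sigma+\frac{n(4n+5)}3\sigma^2+\frac{9n+3}{2n-2}\big((4n+1)\alpha+\sigma\big)^2.$$
Write this form as $P_1\alpha^2+P_2\alpha\sigma+P_3\sigma^2$. Then $P_1>0$ and
\begin{align*}
4P_1P_3-P_2^2&=4n(n+4)(4n+1)(4n+5)-4(8n^2+5n+2)^2\\
&\qquad+16(n+1)(2n-3)(3n+1)(4n+1)\\
&=32(6n^4+2n^3-15n^2-11n-2).
\end{align*}
This is positive for $n\ge2$, since $6n^4\ge24n^2\ge15n^2+18n$. So the form is positive definite, and $Q\ge0$.

If $Q=0$, then $\alpha,\sigma,\vartheta,\beta,B_0,B_+$ and $s$ vanish, and $\bar v=-v_0$. Thus $\tau=0$ and $Ae=v_0\in E^\perp$. The table gives $Q_3=12|v_0|^2$ and $Q_1=(4n+8)|v_0|^2+|B_-|^2$.
\end{proof}

\subsection{From isometric affine actions to horizontal functions}

Let $\G$ act on $L^p(\Omega,\mu)$ as in Theorem \ref{th_rigid}, with linear part \eqref{eq_lamperti} and cocycle $b$. Fix a non-negative $\vp_0\in C_c^\infty(X)$ such that $\sum_{\g}\vp_0\circ\g=1$.

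\begin{df}
An \emph{equivariant family} is a family $f=(f_\omega)_{\omega\in\Omega}$ of functions on $X$ which belongs to $L^p(\Omega;W^{1,p}(B_R))$ for every $R$ and satisfies, almost everywhere,
\begin{equation}\label{eq_equiv}
f_\omega(\g x)=J_\g(\omega)f_{\g^{-1}\omega}(x)+b(\g)(\omega)\qquad(\g\in\G).
\end{equation}
The function $x\mapsto\int_\Omega|\nabla f_\omega(x)|^p\,d\mu$ is then $\G$-invariant. Its integral over $\cD$ is the \emph{energy} of $f$.
\end{df}

\begin{lem}\label{lem_min}
There is an equivariant family of minimal energy. For any such family, $f_\omega$ is $p$-harmonic for almost every $\omega$.
\end{lem}

\begin{proof}
The formula $f_\omega(x)=\sum_\g\vp_0(\g^{-1}x)b(\g)(\omega)$ defines an equivariant family. Let $(f^k)$ be a minimising sequence, and let $m_k\in L^p(\Omega)$ be the mean of $f^k$ over $B_1$. By \eqref{eq_equiv}, $\g\cdot m_k$ is the mean of $f^k$ over $\g B_1$. The Poincar\'e inequality on a ball containing $B_1\cup\g B_1$ shows that $\g\cdot m_k-m_k$ is bounded for each $\g$. Hence so is $\pi(\g)m_k-m_k$.

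As $n\ge2$, the group $\G$ has property (T). By Theorem \ref{th_BFGM}, we can subtract a $\pi$-invariant vector from each $f^k$ so that $(m_k)$ becomes bounded. This affects neither equivariance nor energy. By the Poincar\'e inequality again, $(f^k)$ is now bounded in each of the reflexive spaces $L^p(\Omega;W^{1,p}(B_R))$. A diagonal subsequence converges weakly. Its limit is equivariant, and has minimal energy by lower semicontinuity.

Let $f$ have minimal energy, and take $v\in L^p(\Omega)$ and $\vp\in C_c^\infty(X)$. Adding $t\sum_\g\vp(\g^{-1}x)(\pi(\g)v)(\omega)$ to $f$ preserves equivariance. We differentiate the energy at $t=0$ and unfold the sum over $\G$, obtaining
$$\int_\Omega v(\omega)\int_X|\nabla f_\omega|^{p-2}\ip{\nabla f_\omega}{\nabla\vp}\,d\mu(\omega)=0.$$
So the inner integral vanishes for almost every $\omega$. It suffices to let $\vp$ run over a countable set which is $C^1$-dense in each $C_c^\infty(B_R)$, $R\in\mathbb N$.
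\end{proof}

\begin{proof}[Proof of Theorem \ref{th_rigid}]
Let $f$ be a family of minimal energy. We apply Notation \ref{nt_hessian} to each $f_\omega$, and extend $Z_i$, $\dv Z_i$ and $Q$ by zero outside $U_\omega=\{\nabla f_\omega\ne0\}$. These quantities are jointly measurable in $(\omega,x)$, as they are obtained from limits of difference quotients. By Lemma \ref{lem_parts} and \eqref{eq_bounds}, $Z_i$ and $\dv Z_i$ are integrable on $\Omega\times B_R$ for every $R$.

\smallskip
\emph{Step 1: integration.} Replacing a function $f_\omega$ by $tf_\omega+t'$ multiplies $Z_i$ by $|t|^p$. By \eqref{eq_equiv} and \eqref{eq_lamperti}, the vector field $\overline Z_i=\int_\Omega Z_i\,d\mu$ is therefore $\G$-invariant. If $\vp$ is any $\G$-translate of $\vp_0$, Lemma \ref{lem_parts} gives
\begin{equation}\label{eq_integrated}
\int_\Omega\int_X\vp\dv Z_i=-\int_X\ip{\overline Z_i}{\nabla\vp}=-\int_{\cD}\Big\langle\overline Z_i,\nabla\sum_\g\vp\circ\g\Big\rangle=0.
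\end{equation}
By \eqref{eq_bochner} and Lemma \ref{lem_positive}, it follows that $Q$ vanishes identically on $U_\omega$ for almost every $\omega$.

\smallskip
\emph{Step 2: absence of critical points.} Fix such an $\omega$ with $f_\omega$ non-constant. By Lemma \ref{lem_positive}, $\beta=0$ and $\sigma=0$ throughout $U_\omega$, so $Z_3$ vanishes on this open set. Hence
$$0=\dv Z_3=12u^{p-2}(|Ae|^2-u^2),$$
that is, $|\nabla\log u|=1$ on $U_\omega$. So the continuous function $u$ cannot reach $0$ along a geodesic segment starting in $U_\omega$. Thus $U_\omega=X$.

\smallskip
\emph{Step 3: the pole.} Since $|Ae|=u$, the last assertion of Lemma \ref{lem_positive} gives $\dv Z_1\ge0$. By \eqref{eq_integrated} with $i=1$, we get $\dv Z_1=0$ for almost every $\omega$. As $\tau=0$, we have $Z_1=\frac1p\nabla(u^p)$. So $u^p$ is a positive harmonic function, and $u^p=\int h_\eta^p\,dm(\eta)$ for some finite positive measure $m$. The equality $|\nabla(u^p)|=pu^p$ at the point $o$ reads
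$$\Big|\int\nabla h_\eta(o)\,dm(\eta)\Big|=m(\partial X).$$
The vectors $\nabla h_\eta(o)$ are pairwise distinct unit vectors, so $m$ is carried by a single point $\eta_\omega$. Thus $u$ is a constant multiple of $h_{\eta_\omega}$.

\smallskip
\emph{Step 4: conclusion.} The function $f_\omega$ is harmonic because $\tau=0$. The relation $\nabla u=Ae\perp\HH e$ gives $\nabla f_\omega\perp\HH\nabla h_{\eta_\omega}$. By Lemma \ref{lem_intrinsic}, $\ell_\omega=f_\omega-f_\omega(o)$ belongs to $V_{\eta_\omega}$. When $f_\omega$ is constant, we set $\ell_\omega=0$ and take for $\eta_\omega$ a fixed point of $\partial X$.

The family $(\eta_\omega,\ell_\omega)$ is measurable, since it is determined by $\nabla f_\omega(o)$ and $\nabla u(o)$. We have $\|\ell_\omega\|_o\le C|\nabla f_\omega|$ on $B_1$, so $\int\|\ell_\omega\|_o^p\,d\mu<\infty$. Finally, $v(\omega)=f_\omega(o)$ is the mean of the harmonic function $f_\omega$ over $B_1$, so $v\in L^p(\Omega)$. By continuity, \eqref{eq_equiv} holds at $x=o$, where it gives $(\g\cdot v)(\omega)=f_\omega(\g o)$.
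\end{proof}

\begin{rmq}
Theorem \ref{th_MdlS} fails for $s=p$, which answers the first part of \cite[Question 4.5]{MdlS}. Indeed, suppose that $\G$ preserves $\mu$ and that $b(\g)=\g k-k\in L^{4n+2}$ with $k$ bounded. Truncating $f+k$ at $\pm\|k\|_\infty$ preserves equivariance and increases neither $|f|$ nor $|\nabla f|$. So we may choose a family of minimal energy in which each $f_\omega$ is bounded. Then $\ell_\omega=0$ almost everywhere, and $b$ is bounded. On the other hand, $\G$ has a proper cocycle at this exponent by Proposition \ref{prop_proper}.
\end{rmq}

\section{Wreath products at the critical exponent}\label{sec_critical}

\subsection{Elements with commuting conjugates}

The only feature of wreath products that we need is that lamps at different sites commute.

\begin{theo}\label{th_conj}
Let $2\le n\le7$ and let $\Lambda$ be a countable group containing a torsion-free cocompact lattice $\G$ of $\Sp(n,1)$. Let $\delta\in\Lambda$, and assume that the conjugates $\delta_\g=\g\delta\g^{-1}$, $\g\in\G$, commute with one another. Then every cocycle $b$ of an isometric affine action of $\Lambda$ on an $L^{4n+2}$ space is bounded on $\{\delta_\g\mid\g\in\G\}$.
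\end{theo}

\begin{proof}
We may assume that the space is $L^p(\Omega,\mu)$ and that the linear part has the form \eqref{eq_lamperti}. A change of origin modifies $b$ by a bounded map. By Theorem \ref{th_rigid}, we may therefore assume that
$$b(\g)(\omega)=\ell_\omega(\g o)\qquad(\g\in\G).$$
Let $W$ be the abelian group generated by the $\delta_\g$.

\smallskip
\emph{Step 1: keeping track of the poles.} The Borel set
$$\widetilde\Omega=\{(\omega,\eta_{w\omega})\mid\omega\in\Omega,\ w\in W\}\subset\Omega\times\partial X$$
has countable fibres over $\Omega$, and it is invariant under $(\omega,\eta)\mapsto(w\omega,\eta)$ for $w\in W$. We give it the measure obtained from $\mu$ and the counting measure on the fibres. A \emph{field} is a measurable map $\Phi$ on $\widetilde\Omega$ with $\Phi(\omega,\eta)\in V_\eta$. Put
$$\|\Phi\|^p=\int_\Omega\sum_\eta\|\Phi(\omega,\eta)\|_o^p\,d\mu,\qquad\|\Phi\|_*^p=\int_\Omega\Big(\sum_\eta\|\Phi(\omega,\eta)\|_o\Big)^pd\mu.$$
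The fields with $\|\Phi\|<\infty$ form a closed subspace of $L^p(\widetilde\Omega;T_oX)$, hence a reflexive and strictly convex space. The group $W$ acts linearly on fields, preserving both norms, by
$$(w\Phi)(\omega,\eta)=J_w(\omega)\Phi(w^{-1}\omega,\eta).$$

If $\|\Phi\|_*<\infty$, we define a map $T\Phi:\G\to L^p(\Omega)$ by
$$T\Phi(\g)(\omega)=\sum_\eta\Phi(\omega,\eta)(\g o).$$
Then $T(w\Phi)(\g)=\pi(w)T\Phi(\g)$, and $N_R(T\Phi)^p=\int_\Omega N_R\big(\sum_\eta\Phi(\omega,\eta)\big)^pd\mu$. By the first assertion of Lemma \ref{lem_poles}, the integrands are dominated by a single integrable function. So Fatou's lemma applies to both the lower and the upper limit, and the second assertion of Lemma \ref{lem_poles} gives
\begin{equation}\label{eq_N}
c\|\Phi\|\le N(T\Phi)\le C\|\Phi\|\qquad\text{whenever }\|\Phi\|_*<\infty.
\end{equation}

Let $\Phi_0$ be the field equal to $\ell_\omega$ at $(\omega,\eta_\omega)$ and to $0$ elsewhere. Then $\|\Phi_0\|_*<\infty$ and $T\Phi_0=b|_\G$. The $\|\cdot\|$-closed convex hull of $W\Phi_0$ has a unique element $\Phi_\infty$ of least norm, which is $W$-invariant by uniqueness. It is an almost everywhere limit of convex combinations of the $w\Phi_0$, so Fatou's lemma gives $\|\Phi_\infty\|_*\le\|\Phi_0\|_*$. Thus $T\Phi_\infty$ is defined, and its values are $\pi(W)$-invariant.

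\smallskip
\emph{Step 2: the map $\phi(\g)=b(\delta_\g)$ satisfies $N(\phi)=0$.} The cocycle relation gives
\begin{equation}\label{eq_conj}
\phi(\g)=(1-\pi(\delta_\g))b(\g)+\pi(\g)b(\delta).
\end{equation}
For $w\in W$, expanding $b(w\delta_\g)=b(\delta_\g w)$ gives the familiar identity
$$(1-\pi(w))\phi(\g)=(1-\pi(\delta_\g))b(w),$$
whose right-hand side is bounded in $\g$. Let $\theta$ be a finite formal convex combination of elements of $W$. Then $\phi-\pi(\theta)\phi$ is bounded. Moreover, $\pi(\theta)$ commutes with $\pi(\delta_\g)$, and $1-\pi(\delta_\g)$ annihilates the values of $T\Phi_\infty$. So \eqref{eq_conj} gives
$$\pi(\theta)\phi(\g)=(1-\pi(\delta_\g))\,T(\theta\Phi_0-\Phi_\infty)(\g)+\pi(\theta)\pi(\g)b(\delta).$$
The last term is bounded. By \eqref{eq_N}, we obtain
$$N(\phi)\le2C\|\theta\Phi_0-\Phi_\infty\|.$$
The right-hand side can be made arbitrarily small by the choice of $\theta$. Hence $N(\phi)=0$.

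\smallskip
\emph{Step 3: the map $\phi$ is bounded.} Apply \eqref{eq_conj} to $\g^{-1}$ and use $\pi(\g)b(\g^{-1})=-b(\g)$. This gives
$$\pi(\g)\phi(\g^{-1})=b(\delta)-(1-\pi(\delta))b(\g)=b(\delta)-T(\Phi_0-\delta\Phi_0)(\g).$$
Since $\G_R$ is symmetric, Step 2 shows that $N(T(\Phi_0-\delta\Phi_0))=0$. By the lower bound in \eqref{eq_N}, $\delta\Phi_0=\Phi_0$. The last display now gives $\|\phi(\g^{-1})\|=\|b(\delta)\|$ for every $\g\in\G$.
\end{proof}

\subsection{Property $PL^p$ and the fixed point property}

\begin{proof}[Proof of Theorem \ref{thm_sharp}]
By Proposition \ref{prop_proper}, $\G$ has property $PL^{4n+2}$. If $q>4n+2$ and $H$ has property $PL^q$, then $H\wr\G$ has property $PL^q$ by Theorems \ref{th_MdlS} and \ref{thm_wreath}.

Conversely, assume that $H\wr\G$ has property $PL^q$. Then so does its subgroup $H$. Suppose that $q\le4n+2$. By Theorem \ref{th_MdlS}, $H\wr\G$ has a proper cocycle on an $L^{4n+2}$ space. By Selberg's lemma, $\G$ has a torsion-free subgroup $\G_0$ of finite index. Let $\delta\in\bigoplus_\G H$ have support $\{e\}$. Its $\G_0$-conjugates have pairwise disjoint supports, so they form an infinite commuting set. By Theorem \ref{th_conj} the cocycle is bounded on this set, which contradicts properness.

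For the last assertion, take $H=\Z/2\Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_fixed}]
If $r\ge4n+2$, then $G$ has a proper action on an $L^r$ space by Proposition \ref{prop_proper} and Theorem \ref{th_MdlS}. Such an action has no fixed point.

Let $r<4n+2$ and let $b$ be the cocycle of a continuous isometric affine action of $G$ on an $L^r$ space. Choose a torsion-free cocompact lattice $\G$ of $\Sp(n,1)$ contained in $G$. We apply Proposition \ref{prop_lift} to $b|_\G$, with $L$ trivial, $H=\Z/2\Z$ and the exponents $r<4n+2$. It gives a cocycle $b_1$ of $(\Z/2\Z)\wr\G$ on an $L^{4n+2}$ space such that
$$\|b_1(\delta_\g)\|^{4n+2}\ge K'\|b(\g)\|^r\qquad(\g\in\G),$$
where $\delta_\g$ is the element of $\bigoplus_\G\Z/2\Z$ with support $\{\g\}$. By Theorem \ref{th_conj}, the left-hand side is bounded. So $b$ is bounded on $\G$, and hence on $G$ by cocompactness. As $L^r$ is uniformly convex, the circumcentre of an orbit is a fixed point.
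\end{proof}

\end{document}
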